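# Extensive-rank Matrix Estimation from Entrywise Channels: Exact Limits via State Evolution and Continuation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the estimation of a rotationally invariant $m\times n$ matrix whose entries are observed through a general noisy channel. The main example is a product of two Gaussian factors with rank proportional to $n$. Exact limits for this problem were known for additive Gaussian noise. In the setting $m,n\to\infty$, $m/n\to\delta$, we determine the mutual information for every channel satisfying a mild growth condition. This covers missing entries, outliers, one-bit observations and noisy phaseless observations, at every noise level. The formula is the potential of a two-parameter state evolution, and it holds however many fixed points that recursion has. We also show that (i) with a generic, arbitrarily weak Gaussian side observation, the minimum mean square error is given by the fixed point that minimizes the potential, and (ii) a message passing algorithm attains the error of the smallest fixed point.

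## 1 Introduction

### 1.1 Notations

We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_*$ for the nuclear norm. The symbols $W,w,\xi$ denote standard Gaussian arrays independent of everything else, and $B_\tau$ is a standard Brownian motion. The quadratic Wasserstein distance is $\mathcal W_2$.

Let $f:[0,\infty)\to\mathbb R$ satisfy $f(0)=0$. For an $m\times n$ matrix $R$, the matrix $f[R]$ is obtained by replacing each singular value $\sigma$ with $\sqrt n f(\sigma/\sqrt n)$. If $f$ is Lipschitz, then $R\mapsto f[R]$ is Lipschitz with the same constant.

### 1.2 Informal statement of our results

Let $X\in\mathbb R^{m\times n}$ have entries of unit variance, and let its law be invariant under left and right rotations. For instance, $X=UV^{\mathsf T}/\sqrt r$ with Gaussian factors and $r$ proportional to $n$. Independently for each entry, we observe
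$$Y_{ij}\sim P(\cdot\mid X_{ij}).\tag{1.1}$$
The prior is simple in the basis of singular vectors, while the channel is simple in the basis of entries. Gaussian noise is compatible with both bases. For other channels, the following questions go back to [2] and have remained open [3, 4].

- **Q.1** How much information does $Y$ carry about $X$?
- **Q.2** What is the smallest achievable mean square error?
- **Q.3** When does an efficient algorithm achieve it?

Two simpler problems enter the answer. Let $I_\nu(s)$ be the limiting information per entry when $X$ is observed in Gaussian noise at signal-to-noise ratio (SNR) $s$. It depends only on the limiting singular value law $\nu$. Let
$$J_P(t)=I(x;\sqrt t\,x+w,\,y),\qquad x\sim\mathcal N(0,1),\quad y\sim P(\cdot\mid x).$$

**Informal result 1.** At every noise level,
$$\lim_{n\to\infty}\frac{I(X;Y)}{mn}=\inf_{s\ge0}\ \sup_{t\ge0}\Big\{I_\nu(s)+J_P(t)-\tfrac12\log(1+s+t)\Big\}.\tag{1.2}$$

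For example, if each entry is seen with probability $p$ in Gaussian noise of SNR $\lambda$, then $J_P(t)=\frac p2\log(1+t+\lambda)+\frac{1-p}2\log(1+t)$. If $y=\operatorname{sign}(x)$, then (1.2) is the entropy per entry of the sign pattern of $X$.

**Informal result 2.** The stationarity conditions in (1.2) define two nondecreasing curves in the $(s,t)$ plane. Given a generic, arbitrarily weak side observation, the minimum mean square error (MMSE) is $1/(1+s+t)$ at the crossing selected by (1.2).

**Informal result 3.** Approximate message passing (AMP) attains the error of the first crossing. It is therefore Bayes optimal whenever (1.2) selects that crossing.

Our method has a parallel in the analysis of phase retrieval by Ma, Xu and Maleki [1]. They describe a nonconvex problem by the two nullclines of a planar state evolution. They reach its solution by *continuation*, resetting the weight of a quadratic term at each step from the current state.

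Our continuation acts on the statistical model itself. One row at a time, we replace the log-likelihood of $P$ by a quadratic term whose weight is read from a nullcline. An $\ell_2$ penalty on an auxiliary parameter keeps this path away from phase transitions.

We make three remarks on scope.

1. Rotational invariance is essential to the proof. Products of non-Gaussian factors are not covered.
2. Result 1 needs no side observation. Result 2 does need one in general, since an even channel cannot distinguish $X$ from $-X$.
3. We make no hardness claim when the first crossing is not the selected one.

### 1.3 Related work

#### 1.3.1 Existing theoretical work

Kabashima et al. [2] posed extensive-rank factorization with a general output channel and proposed a replica solution. Maillard et al. [3] argued that this solution is only approximate and developed perturbative corrections.

For Gaussian noise, spherical integrals and rotationally invariant estimators give exact answers [3, 5, 6, 7]. These methods need rotationally invariant noise. General channels have been treated rigorously for rank-one signals, where they reduce to Gaussian noise [8], and for dense random measurements [9, 10]. Neither setting includes (1.1).

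Formula (1.2) has the form predicted for generalized linear models with a Haar sensing matrix [11]. Our theorem thus says that the entries of $X$ carry as much information as its coordinates in a uniformly random basis of $\mathbb R^{mn}$.

#### 1.3.2 Existing work based on AMP

Our algorithm is of the orthogonal AMP type [12]. The closest work is by He et al. [4], who alternate spectral and entrywise denoisers for extensive-rank matrices in non-Gaussian noise. They conjecture that each denoiser sees a Gaussian channel, and derive a state evolution from that conjecture. Theorem 3 proves this property for the iteration (2.2). Theorems 1 and 2 give the limits for all estimators.

#### 1.3.3 Origin of the tools

State-dependent interpolation paths are due to Barbier and Macris [13]. Obtaining concentration at a contact point follows Mourrat [14]. Reeves and Pfister [15] used conditional central limit theorems to compute information increments.

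The graph matrices and the colouring argument of Appendix B come from [16]. Gaussian limits of diagrams appear in [17], and free independence of graph matrices in [18]. We prove the versions that we use.

### 1.4 Organization of the paper

Section 2 states the results and Section 3 proves them. Appendix A contains approximation arguments and the Gaussian channel. Appendix B proves a universality lemma.

## 2 Asymptotic analysis

### 2.1 Asymptotic framework and state evolution

**Definition 1.** A sequence of instances of (1.1) is *converging* if the following hold.

- $m\le n$ and $m/n\to\delta\in(0,1]$. We put $N=mn$.
- $O_1XO_2$ has the law of $X$ for all orthogonal $O_1,O_2$.
- The empirical law $\nu_n$ of the $m$ singular values of $X/\sqrt n$ satisfies $\mathbb E\,\mathcal W_2^2(\nu_n,\nu)\to0$, where $\nu$ is deterministic with second moment one.
- The channel is fixed and has a standard Borel output space. For some probability measure $P_0$, we have $\mathrm{KL}(P(\cdot\mid x)\,\Vert\,P_0)\le C(1+x^2)$.

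We assume this throughout. The next lemma is known in substance [6, 7], and Appendix A proves it under our assumptions.

**Lemma 1.** *The limit $I_\nu(s)=\lim N^{-1}I(X;\sqrt sX+W)$ exists and is concave and unbounded. Let $e_\nu(s)$ be twice its left derivative, with $e_\nu(0)=1$. For all but countably many $s$,*
$$e_\nu(s)=\inf_f\lim_{n\to\infty}N^{-1}\mathbb E\big|X-f[\sqrt sX+W]\big|^2,$$
*where $f$ ranges over bounded Lipschitz functions with $f(0)=0$.*

Closed forms for $e_\nu$ are given in [6, 7]. Let $e_P(t)=2J_P'(t)$ be the MMSE of $x$ given $(\sqrt t\,x+w,y)$.

**Definition 2.** The *nullclines* are
$$F_1(t)=\frac1{e_P(t)}-1-t,\qquad F_2(s)=\frac1{e_\nu(s)}-1-s.$$
The *state evolution* is the recursion
$$t_0=0,\qquad s_k=F_1(t_{k-1}),\qquad t_k=F_2(s_k).\tag{2.1}$$

Both nullclines are nonnegative, nondecreasing and left-continuous (Section 3.2.2). Hence $s_k$ increases to the smallest solution of $s=F_1(F_2(s))$, when there is one.

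### 2.2 Mutual information and MMSE

Define
$$\Psi(s)=\sup_{t\ge0}\big\{J_P(t)-\tfrac12\log(1+s+t)\big\}.$$

**Theorem 1 (mutual information).** *For every converging sequence,*
$$\lim_{n\to\infty}N^{-1}I(X;Y)=\min_{s\ge0}\{I_\nu(s)+\Psi(s)\}.$$

**Theorem 2 (MMSE).** *Let $P_u$ be the channel that outputs $(y,\sqrt u\,x+w)$, and form $F_1$ and $\Psi$ from $P_u$. For all $u>0$ outside a countable set, the following holds. The function $I_\nu+\Psi$ has a minimizer $s_*\ge F_1(0)$. Every such minimizer satisfies $s_*=F_1(F_2(s_*))$, and*
$$\lim_{n\to\infty}N^{-1}\mathbb E\big|X-\mathbb E[X\mid Y,\sqrt uX+W]\big|^2=e_\nu(s_*).$$

### 2.3 Performance of AMP

Starting from $Z^0=0$, consider
$$
\begin{aligned}
R^k&=a_k\,\zeta_k(Z^{k-1},Y)+b_kZ^{k-1}+d_k\mathbf 1\mathbf 1^{\mathsf T}+\epsilon_kW^k,\\
Z^k&=f_k[R^k]-c_kR^k.
\end{aligned}\tag{2.2}
$$
The entrywise denoiser $\zeta_k(z,y)$ is bounded, is Lipschitz in $z$, and depends on $y$ through a finite partition. The function $f_k$ is bounded and Lipschitz. The term $\epsilon_kW^k$ is an optional dither.

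The deterministic constants $a_k,b_k,d_k$ make $R^k-X$ asymptotically orthogonal to $\mathbf 1\mathbf 1^{\mathsf T}$, $X$ and $Z^{k-1}$. We consider denoisers for which this is possible. The constant $c_k$ makes $Z^k$ asymptotically orthogonal to $R^k-X$.

**Theorem 3 (AMP).** *Fix $k\ge1$.*

1. *The pair $(X_{ij},Z^k_{ij})$ converges in law to a centered Gaussian pair. The risk $N^{-1}\mathbb E|X-f_k[R^k]|^2$ has the limit it would have if $R^k-X$ were an independent Gaussian matrix with the same variance per entry.*
2. *For every $\varepsilon>0$, the denoisers can be chosen so that this limit is at most $e_\nu(s_k)+\varepsilon$, with $s_k$ given by (2.1).*

## 3 Proofs of our main results

### 3.1 Background

We use concentration of measure for Gaussian vectors and for Haar measure on $SO(n)$. We also use the convergence of the spectral law of a polynomial in normalized Gaussian matrices to a deterministic, compactly supported limit [24]. Four further facts are needed.

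**(F1)** [19] For any additional data $\mathcal D$, the derivative of $I(\Theta;\tau\Theta+B_\tau\mid\mathcal D)$ in $\tau$ is half the MMSE. The derivative of the MMSE is minus the expected squared Frobenius norm of the posterior covariance. Consequently the MMSE per coordinate satisfies $e'\le-e^2$.

**(F2)** Let $S_u=S+u(S'-S)\in\mathbb R^d$. Differentiating the entropy of $S_u+W$ gives
$$\frac{d}{du}I(S_u;S_u+W\mid\mathcal D)=\mathbb E\big\langle S_u-\mathbb E[S_u\mid S_u+W,\mathcal D],\,S'-S\big\rangle.\tag{3.1}$$
The MMSE is at most $d$. So the informations at $u=0$ and $u=1$ differ by at most $(d\,\mathbb E|S-S'|^2)^{1/2}$.

**(F3)** [21, Proposition 3.1] Suppose $x$ is centered and $\mathbb E\langle x,F(x)\rangle=\mathbb E\langle T(x),\nabla F(x)\rangle$ for all smooth compactly supported vector fields $F$. Then $\mathcal W_2^2(x,\mathcal N(0,I))\le\mathbb E|T(x)-I|^2$. The matrix $T$ is called a Stein kernel of $x$.

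**(F4)** A *flattening* of a tensor is the matrix obtained by dividing its indices into two nonempty groups. Gaussian decoupling and two applications of the noncommutative Khintchine inequality [23] give, for $T\in(\mathbb R^n)^{\otimes4}$,
$$\Big(\mathbb E\Big\|\sum_{ij}(\xi_i\xi_j-\delta_{ij})T_{ij\cdot\cdot}\Big\|^2\Big)^{1/2}\le C\log n\cdot\max_{\text{flattenings}}\|T\|.$$

### 3.2 Proof of Theorem 1

#### 3.2.1 Roadmap of the proof

Appendix A reduces the theorem to the case
$$X=f_0[\Gamma],\qquad Y_{ij}=\varphi(X_{ij},A_{ij})+W_{ij}.\tag{3.2}$$
Here $\Gamma,A,W$ are independent standard Gaussian matrices, $f_0$ is bounded and Lipschitz, and $\varphi$ is smooth and bounded with bounded derivatives. Put $\bar s=\sup|\partial_x\varphi|^2$.

Let $x\in\mathbb R^d$ be random and let $\mathcal D$ be data. We write $\mathsf I_P(x\mid\mathcal D)$ for the conditional information gained by passing each coordinate of $x$ through a fresh copy of $P$. We write $\mathsf I_s(x\mid\mathcal D)$ for the same quantity with a Gaussian channel of SNR $s$. The *defect* is
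$$\operatorname{Def}(x\mid\mathcal D)=\Big|\frac{\mathsf I_P(x\mid\mathcal D)}d-\min_{0\le s\le\bar s}\Big\{\frac{\mathsf I_s(x\mid\mathcal D)}d+\Psi(s)\Big\}\Big|.$$
We will see that $\Psi$ vanishes on $[\bar s,\infty)$. Theorem 1 is therefore the statement $\operatorname{Def}(X)\to0$.

With $S=\varphi(x,A)$, we have $\mathsf I_P(x\mid\mathcal D)=I(S;S+W\mid\mathcal D)-I(S;S+W\mid x,\mathcal D)$. Apply (F2) to both terms, conditioning on $(x,x')$ in the second. This gives
$$|\operatorname{Def}(x\mid\mathcal D)-\operatorname{Def}(x'\mid\mathcal D)|\le C\,(\mathbb E|x-x'|^2/d)^{1/2},\tag{3.3}$$
where $C$ depends only on $\varphi$. Any coupling of the conditional laws may be used.

We show that the defect vanishes first for scalars, then for vectors, and finally for $X$.

**Lemma 2 (scalars).** *If $v\in[0,1]$ and $x=z+\sqrt v\,w$ with $z\sim\mathcal N(0,1-v)$, then $\operatorname{Def}(x\mid z)=0$.*

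**Lemma 3 (vectors with Haar covariance).** *Let $\Lambda\succeq0$ be deterministic and diagonal, with $\|\Lambda\|\le C$ and $\operatorname{tr}\Lambda/n\to1$. Let $O$ be Haar on $SO(n)$. Then $\operatorname{Def}(O\Lambda^{1/2}\xi\mid O)\to0$.*

Given the other observations, a row of $X$ turns out to be nearly Gaussian. Its covariance depends on the data and need not be rotationally invariant. The next lemma handles such covariances.

Divide a set of indices into a fixed number of *types*, each of size between $cn$ and $Cn$. Attach an independent standard Gaussian vector $g_{ij}$ of fixed dimension to each unordered pair of distinct indices. Consider a matrix function of $g$ whose rows form one type and whose columns form one type. It is *equivariant* if it commutes with all type-preserving permutations.

**Lemma 4 (universality).** *Let $G=G(g)$ be an equivariant $n\times n$ matrix indexed by a single type. Suppose $\|G\|\le L$ and $\sqrt n\,G$ is $L$-Lipschitz, with $L$ independent of $n$. Then*
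$$\limsup\operatorname{Def}(G\xi\mid G)\le C\limsup\big|(\mathbb E|G|^2/n)^{1/2}-1\big|,$$
*where $C$ depends only on $\varphi$.*

Lemma 4 is proved in Appendix B. One continuation argument, Lemma 6, takes us from scalars to vectors and then from rows to the whole matrix. The concentration needed in both applications comes from Lemma 5.

#### 3.2.2 Properties of $F_1$, $F_2$ and $\Psi$

Linear estimation gives $e_P(t)\le1/(1+t)$ and $e_\nu(s)\le1/(1+s)$, so $F_1,F_2\ge0$. By (F1), $(1/e)'\ge1$. Thus $F_1$ is nondecreasing, and so is $F_2$ after passing to the limit. The function $F_1$ is continuous, and $F_2$ is left-continuous by definition.

The derivative of $t\mapsto J_P(t)-\frac12\log(1+s+t)$ is
$$\frac12\Big(\frac1{1+F_1(t)+t}-\frac1{1+s+t}\Big).\tag{3.4}$$
Hence $t$ attains the supremum defining $\Psi(s)$ whenever $s=F_1(t)$. The function $\Psi$ is $\frac12$-Lipschitz. It is nonnegative because $J_P(t)\ge\frac12\log(1+t)$. These statements hold for every channel in Definition 1.

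*Proof of Lemma 2.* The Fisher information of the channel (3.2) is at most $\bar s$. The Bayesian Cramér–Rao inequality therefore gives $F_1\le\bar s$.

For $v=1/(1+t)$,
$$\mathsf I_P(x\mid z)=J_P(t)-\tfrac12\log(1+t),\qquad \mathsf I_s(x\mid z)=\tfrac12\log\frac{1+s+t}{1+t}.$$
So $\mathsf I_P\le\mathsf I_s+\Psi(s)$ for all $s$, with equality at $s=F_1(t)$.

By (F2), $\mathsf I_P(x\mid z)\to0$ as $t\to\infty$. Together with (3.4), this shows that $\Psi(s)=0$ for $s\ge\bar s$. The case $v=0$ follows. ∎

#### 3.2.3 Stability of posterior means

Consider a sequence of models indexed by $N$. Each has a hidden variable $\gamma$ and an independent known variable $O$, which may be absent. Let $\Theta$ and $D$ be functions of $(\gamma,O)$, of dimension at most $CN$ and norm at most $C\sqrt N$. Set
$$\mathcal D_\tau=(O,\ D+W,\ \tau\Theta+B_\tau),\qquad \hat\Theta_\tau=\mathbb E[\Theta\mid\mathcal D_\tau],\qquad e(\tau)=N^{-1}\mathbb E|\Theta-\hat\Theta_\tau|^2.$$
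A sequence $\tau=\tau_N$ in a compact subset of $(0,\infty)$ is *regular* if
$$\lim_{h\downarrow0}\limsup_N\,[e(\tau-h)-e(\tau+h)]=0.$$

Let $i_\tau$ be the logarithm of the posterior density relative to the prior, evaluated at the true $\gamma$. With $S=(D,\sqrt\tau\,\Theta)$ and $\tilde W=(W,B_\tau/\sqrt\tau)$,
$$i_\tau=-\log\mathbb E_{\gamma'}\exp\Big(\langle S(\gamma')-S(\gamma),\tilde W\rangle-\tfrac12|S(\gamma')-S(\gamma)|^2\Big).\tag{3.5}$$
We assume that for each $\kappa>0$ there is $c>0$ such that, for large $N$ and uniformly for bounded $\tau$,
$$\mathbb P(|i_\tau-\mathbb Ei_\tau|>\kappa N)\le e^{-cN}.\tag{3.6}$$

Condition (3.6) holds when $\gamma$ is standard Gaussian and $S$ is $C$-Lipschitz in $\gamma$. Indeed, project $\tilde W$ onto a ball of radius $C\sqrt N$, which changes it with exponentially small probability. Then (3.5) is $O(\sqrt N)$-Lipschitz in $(\gamma,\tilde W)$.

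It still holds if, in addition, $O$ is Haar on $SO(N)$ and $S$ is $C\sqrt N$-Lipschitz in $O$. In that case (3.5) is $O(N)$-Lipschitz in $O$, and Haar concentration applies.

**Lemma 5.** *Assume (3.6). Along a regular sequence, write $\hat\Theta=\hat\Theta_\tau$ and $e=e(\tau)$.*

*(a) $|\Theta-\hat\Theta|^2/N-e\to0$ in probability.*

*(b) Let $Z$ be a further observation that does not use $B$ after time $\tau$, with $I(\Theta;Z\mid\mathcal D_\tau)=o(N)$. Then $\mathbb E|\mathbb E[\Theta\mid\mathcal D_\tau,Z]-\hat\Theta|^2=o(N)$.*

*(c) Suppose $O$ is absent. For every $\varepsilon>0$ there are $L$, independent of $N$, and $L$-Lipschitz functions $\tilde\Theta$ of $\mathcal D_\tau$ such that $\mathbb E|\tilde\Theta-\hat\Theta|^2\le\varepsilon N$ for large $N$.*

*Proof. Part (a).* Fix a small $\varepsilon>0$, and choose $h$ with $e(\tau-h)\le e+\varepsilon$ for large $N$. Itô's formula for the posterior density gives the pointwise identity [20]
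$$i_\tau-i_{\tau-h}=\int_{\tau-h}^\tau\langle\Theta-\hat\Theta_u,dB_u\rangle+\frac12\int_{\tau-h}^\tau|\Theta-\hat\Theta_u|^2du.$$
The martingale has quadratic variation $O(N)$. By (3.6), the last integral therefore concentrates exponentially around its mean. Put $\bar\Theta=h^{-1}\int_{\tau-h}^\tau\hat\Theta_u\,du$. Convexity gives
$$\mathbb P\big(|\Theta-\bar\Theta|^2>(e+2\varepsilon)N\big)\le e^{-cN}.\tag{3.7}$$

The data $\mathcal D_\tau$ are sufficient for the observation path up to time $\tau$. So $\mathbb E|\bar\Theta-\hat\Theta|^2\le2\varepsilon N+o(N)$ by Pythagoras. It follows that the positive part of $|\Theta-\hat\Theta|^2/N-e$ has expectation $O(\sqrt\varepsilon)+o(1)$. This variable has mean zero, which proves (a).

*Part (b).* Let $R$ be the increment of $u\Theta+B_u$ over $[\tau,\tau+h]$. By (F1),
$$\tfrac h2Ne(\tau+h)\le I(\Theta;R\mid\mathcal D_\tau)\le I(\Theta;Z\mid\mathcal D_\tau)+\tfrac h2\,\mathbb E\big|\Theta-\mathbb E[\Theta\mid\mathcal D_\tau,Z]\big|^2.$$
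Use Pythagoras, let $N\to\infty$, and then let $h\to0$.

*Part (c).* Let $\pi_a$ be the posterior law of $\Theta$ at the data value $a$, and let $V(a)$ be the trace of its covariance. Let $\mathcal T$ be the set of $a$ with the following two properties:

- for some point $z(a)$, the measure $\pi_a$ has mass at most $e^{-cN/2}$ outside the ball of radius $\sqrt{(e+2\varepsilon)N}$ about $z(a)$;
- $V(a)\ge(e-\sqrt\varepsilon)N$.

The first property has probability tending to one, by (3.7) and sufficiency. It implies $V(a)\le(e+2\varepsilon+o(1))N$. Since $\mathbb EV=eN$, Markov's inequality gives $\mathbb P(\mathcal T^c)\le2\sqrt\varepsilon+o(1)$.

If $|a-a'|\le\kappa\sqrt N$, then $\pi_{a'}\le e^{C\kappa N}\pi_a$. Choose $\kappa=c/(4C)$. For such $a,a'\in\mathcal T$,
$$V(a')+|\hat\Theta(a')-z(a)|^2\le(e+2\varepsilon+o(1))N.$$
Applying this also with $a'=a$ yields $|\hat\Theta(a)-\hat\Theta(a')|\le4\varepsilon^{1/4}\sqrt N$.

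Take a maximal $\kappa\varepsilon^{1/4}\sqrt N$-separated subset of $\mathcal T$. On this subset $\hat\Theta$ is $(C/\kappa)$-Lipschitz. For close pairs this is the last bound, and for distant pairs it follows from boundedness.

Extend this restriction by Kirszbraun's theorem and project onto the ball of radius $C\sqrt N$. The resulting function differs from $\hat\Theta$ by $O(\varepsilon^{1/4})\sqrt N$ on $\mathcal T$. Its mean square error is $O(\sqrt\varepsilon)N$, and $\varepsilon$ was arbitrary. ∎

#### 3.2.4 Continuation

Let $x=(x_1,\dots,x_M)$ consist of blocks in $\mathbb R^d$, with $M\to\infty$, $N=Md$ and $\mathbb E|x_1|^2\le Cd$. Let $O$ be known. Assume that each permutation of the blocks, accompanied by a one-to-one transformation of $O$, preserves the joint law.

Fix a small $\eta>0$ and a finite $\eta$-net $\mathcal S$ of $[0,\bar s]$. Set aside a *reservoir* $\mathcal R$ of $\lfloor\eta M\rfloor$ blocks. A *configuration* $c$ assigns to each block outside $\mathcal R$ either the channel $P$ or a Gaussian channel with SNR in $\mathcal S$. Each of these channels must be used at least $\lfloor\eta M/|\mathcal S|\rfloor$ times.

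For each $j\notin\mathcal R$, choose a function $\Theta_j$ of $x$. Let $\mathcal D(c,j,\tau)$ consist of $O$, the outputs of the blocks outside $\mathcal R\cup\{j\}$, and $\tau\Theta_j+B_\tau$. Let $\mathcal I_{c,j}(\tau)$ be the information about $x$, given $O$, in these data together with the output of block $j$.

**Lemma 6.** *Suppose that for every $\eta$ the $\Theta_j$ can be chosen so that:*

*(H1) $|\Theta_j|^2\le C_\eta N$ and $|\mathcal I_{c,j}(\tau)-\mathcal I_{c,j'}(\tau)|\le C_\eta\tau d$;*

*(H2) $\operatorname{Def}(x_j\mid\mathcal D(c,j,\tau))\to0$ along every sequence, or subsequence, of triples $(c,j,\tau)$ for which $\tau$ is regular for estimating $\Theta_j$.*

*Then $\operatorname{Def}(x\mid O)\to0$.*

*Proof.* Start from a configuration $c_0$ that uses $P$ as often as allowed. At step $k$, convert one block $j_k$ from $P$ to a Gaussian channel with SNR $s_k\in\mathcal S$, obtaining $c_{k+1}$. Continue for as long as allowed.

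All but $O(\eta M)$ blocks are converted. Each block carries $O(d)$ information, so the others affect the total by $O(\eta N)$. Restricting $s$ to $\mathcal S$ changes the minimum in the defect by $O(\eta)$. Fix a small $\tau_0>0$.

*Upper bound.* Take all $s_k$ equal to one value $s\in\mathcal S$. The chain rule gives
$$\mathcal I_{c_k,j_k}(\tau)\le\mathcal I_{c_{k+1},j_k}(\tau)+d\,\Psi(s)+d\operatorname{Def}(x_{j_k}\mid\mathcal D(c_k,j_k,\tau)).$$
The average of this defect over $\tau\in[\tau_0,2\tau_0]$ tends to zero uniformly in $k$. To see this, take any sequence of indices $k$. Along a subsequence, the monotone functions $e$ converge pointwise. Every continuity point of the limit is regular, so (H2) and bounded convergence apply.

Sum over $k$, and use (H1) to pass from $j_k$ to $j_{k+1}$. We obtain
$$\mathsf I_P(x\mid O)\le\mathsf I_s(x\mid O)+N\Psi(s)+N\big(C\eta+C_\eta\tau_0+o(1)\big).$$

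*Lower bound.* Here $s_k$ is chosen from the current state. Introduce the penalized value
$$H_k=\min_{0\le\tau\le2\tau_0}\big\{\mathcal I_{c_k,j_k}(\tau)+\mu N(\tau-\tau_0)^2\big\}.$$
Since $0\le\mathcal I'\le C_\eta N$, a sufficiently large constant $\mu$ places every minimizer $\tau_k^*$ in $[\tau_0/2,\tau_0]$.

By minimality, the second difference of $\mathcal I_{c_k,j_k}$ at $\tau_k^*$ with step $2h$ is at least $-8\mu Nh^2$. Removing the output of block $j_k$ changes this function by $O(d)$. By (F1) and monotonicity, the MMSE of $\Theta_{j_k}$ given $\mathcal D(c_k,j_k,\tau)$ thus satisfies
$$e(\tau_k^*-h)-e(\tau_k^*+h)\le16\mu h+O\big(1/(Mh)\big).$$
So the minimizers are regular, whatever the earlier choices were. By (H2), the defect at $\tau_k^*$ tends to zero uniformly in $k$.

Choose $s_k\in\mathcal S$ to nearly attain the minimum in that defect. Using $\tau_k^*$ as a trial value in $H_{k+1}$ gives
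$$H_{k+1}+d\,\Psi(s_k)\le H_k+d\big(C\eta+C_\eta\tau_0+o(1)\big).$$
Sum over $k$, and assign SNR zero to every unconverted block. Let $s_1,\dots,s_M$ now denote the SNRs of all the blocks, and let $\mathsf I_{\mathbf s}$ be the information in the corresponding Gaussian observation. Then
$$\mathsf I_P(x\mid O)\ge\mathsf I_{\mathbf s}(x\mid O)+d\sum_j\Psi(s_j)-N\big(C\eta+C_\eta\tau_0+o(1)\big).\tag{3.8}$$

We claim that
$$\mathsf I_{\mathbf s}(x\mid O)\ge\frac1M\sum_j\mathsf I_{s_j}(x\mid O).\tag{3.9}$$
Let $0=s^{(0)}<s^{(1)}<\cdots$ be the distinct SNRs. Split the observation into independent layers. Layer $l$ supplies SNR $s^{(l)}-s^{(l-1)}$ to the $M_l$ blocks with $s_j\ge s^{(l)}$.

Apply the chain rule over layers. The contribution of layer $l$ can only decrease if the lower layers are revealed on all blocks, because the observations are independent given $x$. After this change, the contribution is a concave function of $M_l$, by exchangeability and the same monotonicity. It is therefore at least $(M_l/M)(\mathsf I_{s^{(l)}}-\mathsf I_{s^{(l-1)}})$. Summing over $l$ proves (3.9).

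Combine (3.8) and (3.9), and bound the average over $j$ below by the minimum over $s$. In both bounds let $M\to\infty$, then $\tau_0\to0$, then $\eta\to0$. ∎

#### 3.2.5 Proof of Lemma 3

By (3.3), we may replace $\xi$ with its projection onto the ball of radius $2\sqrt n$. Apply Lemma 6 to $x=O\Lambda^{1/2}\xi$ with $d=1$ and
$$\Theta=\Theta_j=x_{\mathcal R\cup\{j\}}\in\mathbb R^k,\qquad k=|\mathcal R|+1.$$
Changing $j$ exchanges one scalar observation of SNR $\tau$, so (H1) holds. Condition (3.6) holds with $\gamma=(\xi,A)$.

Consider a regular sequence. By Lemma 5(a), along a subsequence, $|\Theta-\hat\Theta|^2/k$ converges in probability to a constant $v$. Since $|\Theta|^2/k\to1$, we also have $|\hat\Theta|^2/k\to1-v$.

Let $\Theta'$ be a conditionally independent posterior sample. Apply Lemma 5(b) to
$$Z=\big(\Theta',\ \operatorname{sign}\langle\Theta-\hat\Theta,\Theta'-\hat\Theta\rangle\big),$$
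whose conditional information is bounded. It follows that $\mathbb E|\langle\Theta-\hat\Theta,\Theta'-\hat\Theta\rangle|=o(k)$.

Rotating the rows of $O$ indexed by $\mathcal R\cup\{j\}$, together with $B_\tau$, preserves the model. So the random posterior law of $x_j$ is distributed as the posterior law of $\langle\theta,\Theta\rangle$, where $\theta$ is an independent, known, uniform unit vector.

For $|z|^2\le Ck$ we have $\mathbb E_\theta e^{\mathrm i\langle\theta,z\rangle}=e^{-|z|^2/2k}+o(1)$. Expanding the square with two posterior samples now gives, for each real $u$,
$$\mathbb E\Big|\mathbb E\big[e^{\mathrm iu\langle\theta,\Theta-\hat\Theta\rangle}\mid\theta,\mathcal D\big]-e^{-u^2v/2}\Big|^2\to0.$$
The expected second moments also converge. Hence the centered posterior law converges to $\mathcal N(0,v)$ in mean square $\mathcal W_2$ distance. The posterior mean $\langle\theta,\hat\Theta\rangle$ converges in $\mathcal W_2$ to $\mathcal N(0,1-v)$. Lemma 2 and (3.3) give (H2). ∎

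#### 3.2.6 From rows to the matrix

Apply Lemma 6 to the rows of $X$, with $M=m$, $d=n$ and no $O$. Put $k=|\mathcal R|+1$ and
$$\Sigma=k^{-1}X_{\mathcal R\cup\{j\}}^{\mathsf T}X_{\mathcal R\cup\{j\}},\qquad \Theta_j=(\sqrt n\,\Sigma_{ab})_{a<b}.$$
Then $\|\Sigma\|\le C_\eta$, and $\Theta_j$ is a $C_\eta$-Lipschitz function of $\Gamma$. So (3.6) holds with $\gamma=(\Gamma,A)$. Rotational invariance also gives $\mathbb E(\Sigma_{aa}-1)^2\to0$.

*Verification of (H1).* Interpolate linearly between $\sqrt\tau\,\Theta_j$ and $\sqrt\tau\,\Theta_{j'}$, and use (3.1). Regard the estimation error of the interpolated $\Theta$ as a symmetric matrix with zero diagonal. Its operator norm is at most $C_\eta\sqrt n$. It is paired with $(\sqrt n/k)(x_{j'}x_{j'}^{\mathsf T}-x_jx_j^{\mathsf T})$, whose nuclear norm is at most $C_\eta\sqrt n$. The change in information is therefore at most $C_\eta\tau n$.

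*Verification of (H2).* Fix a regular sequence, write $\mathcal D=\mathcal D(c,j,\tau)$, and put $K=\mathbb E[\Sigma\mid\mathcal D]$. We first show that the conditional law of row $j$ is close to $\mathcal N(0,K)$.

Rotations of the rows in $\mathcal R\cup\{j\}$ preserve the prior, the matrix $\Sigma$ and the data. Given $\mathcal D$, the row $x_j$ therefore has the law of $X_{\mathcal R\cup\{j\}}^{\mathsf T}\theta$, where $\theta$ is a hidden uniform unit vector. Replacing $\theta$ with an $\mathcal N(0,I/k)$ vector changes this by $o(\sqrt n)$ in $L^2$.

Add independent $\mathcal N(0,\varepsilon I)$ noise. We obtain a vector $x'$ whose law given $(\Sigma,\mathcal D)$ is $\mathcal N(0,\Sigma+\varepsilon I)$. It satisfies
$$I(\Sigma;x'\mid\mathcal D)\le\tfrac n2\log(1+C_\eta/\varepsilon)=o(N).$$
Lemma 5(b), together with the concentration of the diagonal of $\Sigma$, gives
$$\mathbb E\big|\mathbb E[\Sigma\mid\mathcal D,x']-K\big|^2=o(n).$$

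By Gaussian integration by parts, $\mathbb E[\Sigma\mid\mathcal D,x']+\varepsilon I$ is a Stein kernel of $x'$ given $\mathcal D$. Apply (F3) to $(K+\varepsilon I)^{-1/2}x'$. The expected squared $\mathcal W_2$ distance between the conditional law of $x'$ and $\mathcal N(0,K+\varepsilon I)$ is then $o(n)$. Letting $\varepsilon\to0$ in (3.3), we conclude that
$$\operatorname{Def}(x_j\mid\mathcal D)-\operatorname{Def}(K^{1/2}\xi\mid K)\to0.\tag{3.10}$$

It remains to apply Lemma 4. The types are the columns, the rows in $\mathcal R\cup\{j\}$, and the remaining rows grouped by channel. The array $g$ collects $\Gamma$, $A$, $W$ and $B_\tau/\sqrt\tau$. The matrix $K$ is equivariant, and the data are Lipschitz in $g$.

By Lemma 5(c), $K$ can be approximated to any accuracy, in normalized mean square, by a symmetric $\tilde K$ such that $\sqrt n\,\tilde K$ is Lipschitz in $g$. Apply to the eigenvalues of $\tilde K$ a bounded Lipschitz function that uniformly approximates the square root on $[0,C_\eta]$. Then average over type-preserving permutations. By convexity, averaging does not increase the error, the operator norm bound or the Lipschitz constant.

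For each $\varepsilon>0$, this produces $G$ as in Lemma 4 with $\mathbb E|G-K^{1/2}|^2\le\varepsilon^2n$. Since $\mathbb E\operatorname{tr}K/n\to1$, Lemma 4 and (3.3) give $\operatorname{Def}(K^{1/2}\xi\mid K)\to0$. With (3.10), this proves (H2) and completes the proof of Theorem 1. ∎

### 3.3 Proof of Theorem 2

Let $V(u)$ be the limit in Theorem 1 for the channel $P_u$. It is concave. By (F1), the MMSE converges to $2V'(u)$ at every $u>0$ where $V$ is differentiable. Fix such a $u$.

A minimizer exists because $I_\nu$ is unbounded and $\Psi\ge0$. For $s\le F_1(0)$, the supremum defining $\Psi$ is attained at $t=0$. Since $e_\nu(s)\le1/(1+s)$, the function $I_\nu+\Psi$ is nonincreasing on $[0,F_1(0)]$. Hence there is a minimizer $s_*\ge F_1(0)\ge u$.

We have $J_{P_u}(t)=J_P(t+u)$. The function $\Psi$ for $P_{u+h}$, evaluated at $s_*+h$, therefore equals
$$\sup_{t'\ge u+h}\big\{J_P(t')-\tfrac12\log(1+s_*-u+t')\big\}.$$
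For $h>0$, this is at most its value at $h=0$. The same is true for small $h<0$, because (3.4) and $s_*\ge F_1(0)$ show that the expression in braces is nondecreasing for $t'\le u$. Thus
$$V(u+h)-V(u)\le I_\nu(s_*+h)-I_\nu(s_*)$$
for small $h$ of either sign. The concave function $I_\nu$ is therefore differentiable at $s_*$, and $2V'(u)=e_\nu(s_*)$.

Put $t_*=F_2(s_*)$, so that $2I_\nu'(s_*)=1/(1+s_*+t_*)$. Suppose $s_*>F_1(t_*)$. For $s$ near $s_*$, (3.4) restricts the supremum defining $\Psi(s)$ to $t\ge t_*+h$, for some $h>0$. Decreasing $s$ slightly then decreases $I_\nu+\Psi$, a contradiction.

If $s_*<F_1(t_*)$, then $t_*>0$ and the supremum is restricted to $t\le t_*-h$. Increasing $s$ gives the same contradiction. So $s_*=F_1(t_*)$. ∎

### 3.4 Proof of Theorem 3

We use the diagrams of Appendix B, with rows and columns as the two types. Couple $X$ with $\Gamma$ as in Appendix A, and realize $Y_{ij}$ as a measurable function of $X_{ij}$ and a Gaussian $A_{ij}$.

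Each iterate can be approximated to any accuracy, in normalized mean square, by a Lipschitz equivariant function of the underlying Gaussians. For the entrywise step, approximate the indicators of the finite partition by Lipschitz functions, and use the total variation convergence of $X_{ij}$ from Appendix A. So Lemma 8 applies to every iterate whose entries have mean tending to zero.

Divide the proper diagrams into two classes. Class I consists of the single edge representing $\Gamma$ and all proper diagrams that are not links. Class II consists of all other links. We show by induction that $X$ and $Z^k$ are approximated by combinations from class I, and that $R^k-X$ is approximated by combinations from class II.

We will use the following consequence of (B.4). In limiting expected inner products of Lipschitz spectral functions of polynomials in links, the links may be replaced with independent Gaussian matrices. Indeed, the expected spectral moments converge to those of a compactly supported law, so the spectral functions can be approximated by odd polynomials. In particular, $X$ is asymptotically orthogonal to class II, which starts the induction.

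*Entrywise step.* By Lemma 10(b), entries from class I are jointly asymptotically Gaussian and independent of $A_{ij}$. In the limit, the conditional mean of any such entry, given $(X_{ij},Z^{k-1}_{ij},A_{ij},W^k_{ij})$, is linear in the first two variables. The choice of $a_k,b_k,d_k$ therefore makes $R^k-X$ asymptotically centered and orthogonal to class I. Lemma 8 places it in class II.

*Spectral step.* Under the Gaussian replacement, $R^k-X$ becomes a Gaussian matrix independent of $\Gamma$. This proves the assertion about the risk. Every class II link becomes a multiple of that matrix plus an independent Gaussian matrix. The choice of $c_k$ thus makes $Z^k$ asymptotically orthogonal to class II. Its entries have mean tending to zero, since $\|f_k[R^k]\|=O(\sqrt n)$. Lemma 8 places it in class I, and Lemma 10(b) completes part 1.

For part 2, let $1/\tilde s_k$ be the limiting variance of $R^k_{ij}-X_{ij}$. Let $\tilde t_k$ be the SNR at which the limit of $Z^k_{ij}$ observes $X_{ij}$. By orthogonality, the best linear estimate of $X$ from $(R^k,Z^{k-1})$ has error $1/(1+\tilde s_k+\tilde t_{k-1})$. The best one from $(R^k,Z^k)$ has error $1/(1+\tilde s_k+\tilde t_k)$.

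Up to a constant and the dither, the outputs of $\zeta_k$ and $f_k$ are such linear estimates. Take $\zeta_k$ close to the scalar posterior mean. Take a small dither that moves $\tilde s_k$ off the exceptional set of Lemma 1, and take $f_k$ nearly optimal. Then
$$\tilde s_k\ge F_1(\tilde t_{k-1})-\varepsilon',\qquad \tilde t_k\ge F_2(\tilde s_k)-\varepsilon',$$
with $\varepsilon'$ arbitrarily small. Monotonicity and left-continuity finish the proof. If $F_1(0)=0$, then $s_k=0$ and the zero estimator suffices. ∎

## Appendix A. Approximation arguments

### A.1 Reduction to (3.2)

Each row of $X$ has a uniform direction, independent of its length. Its squared length divided by $n$ tends to one in $L^1$. Hence $X_{ij}$ converges to $\mathcal N(0,1)$ in total variation, with uniformly integrable squares.

We change the channel in three steps. Each step changes $N^{-1}I(X;Y)$, for large $n$, by an arbitrarily small amount. The same estimates apply to $J_P(t)$ uniformly in $t$, and hence to $\Psi$ uniformly in $s$.

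*Finite output.* Let $Y^q$ be the quantization of $Y$ along an increasing sequence of finite partitions that generates the Borel sets. Put $\ell(x)=\mathrm{KL}(P(\cdot\mid x)\Vert P_0)$, and let $\ell_q$ be the same divergence after quantization. Then $\ell_q\uparrow\ell$. Compare the law of $Y$ given $(X,Y^q)$ with the product of the laws $P_0(\cdot\mid Y^q_{ij})$. This gives
$$0\le I(X;Y)-I(X;Y^q)\le N\,\mathbb E[\ell(X_{11})-\ell_q(X_{11})].$$
By the growth assumption, the expectation tends to zero as $n\to\infty$ and then $q\to\infty$.

*Gaussian noise.* Write the finite output as $\chi(x,a)\in\{1,\dots,q\}$, with $a$ Gaussian. Replace it with $L\chi(x,a)+w$. The loss per entry is at most $H(\chi\mid L\chi+w)$. By Fano's inequality, this tends to zero as $L\to\infty$, uniformly in the input law.

*Smoothing.* Approximate $L\chi$ in Gaussian $L^2$ by a smooth, compactly supported $\varphi$. Apply (F2) as in the derivation of (3.3).

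Finally we approximate the prior. Couple $X$ with a Gaussian matrix $\Gamma$ by giving them the same ordered singular vectors. The limiting singular value law of $\Gamma/\sqrt n$ has no atoms, so a monotone map transports it to $\nu$. Approximate this map in $L^2$ by a bounded Lipschitz $f_0$ with $f_0(0)=0$ and second moment one.

Then $\limsup N^{-1}\mathbb E|X-f_0[\Gamma]|^2$ can be made arbitrarily small, and (3.3) completes the reduction. The minimum in Theorem 1 is attained because $I_\nu$ is unbounded.

### A.2 Proof of Lemma 1

We may take the singular values of $X$ to be deterministic, since this changes $X$ by $o(\sqrt N)$ in $L^2$. Use Lemma 5 with $\Theta=\gamma=X$ and no other data. By invariance, the law of (3.5) given $X$ does not depend on $X$. Also, (3.5) is $O(\sqrt N)$-Lipschitz in the noise. So (3.6) holds.

Pass to a subsequence along which the MMSE functions converge pointwise, and let $s>0$ be a continuity point of the limit. Lemma 5(c) gives a nearly optimal $L$-Lipschitz estimator. Averaging over left and right orthogonal transformations makes it equivariant under them.

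Such an estimator maps a diagonal matrix with entries $\sigma_a$ to a diagonal matrix with entries $z_a$. Exchanging two entries shows that $|z_a-z_b|\le L|\sigma_a-\sigma_b|$. Changing one sign shows that $|z_a|\le L\sigma_a$. At each input $R$, the estimator thus equals $f[R]$ for some $L$-Lipschitz $f$ with $f(0)=0$.

For a fixed $f$ in this class, the normalized loss converges in $L^1$ to a constant. This follows by approximating $X$ with $f_0[\Gamma]$, and then both functions with odd polynomials. The convergence is uniform over the class, by compactness on bounded intervals and uniform integrability.

So the subsequential MMSE equals the infimum in Lemma 1 at every continuity point. Truncation allows $f$ to be bounded. That infimum does not depend on the subsequence, so integrating with (F1) proves that $I_\nu$ exists and is concave.

It remains to show that $I_\nu$ is unbounded. For some $c\in(0,1/2)$, at least $cm$ singular values exceed $c\sqrt n$. Condition on the left singular vectors and fix a matrix $Z$. The event $|X-Z|\le h\sqrt N$ forces half of the first $\lfloor cm\rfloor$ right singular vectors to lie within $Ch$ of prescribed points.

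Revealing these vectors successively bounds the probability of the event by $2^m(Ch)^{c'N}$. For $Z=X+W/\sqrt s$ and $h=2/\sqrt s$, the event has probability tending to one. Data processing gives $I_\nu(s)\ge c''\log s-C$. ∎

## Appendix B. Universality

### B.1 Diagram matrices

We work with the typed indices and the Gaussian array $g$ of Section 3.2.1. We write $U\prec n^a$ if $\|U\|_{L^p}=O(n^{a+\varepsilon})$ for every fixed $p<\infty$ and $\varepsilon>0$.

A *diagram* $\alpha$ is a finite simple graph with typed vertices and an ordered list of $r$ distinct *roots*. Each edge $e$ carries a nonconstant multivariate Hermite polynomial $H_e$. Non-root vertices may not be isolated. If there are $v$ of them, put
$$M_\alpha(i_1,\dots,i_r)=n^{-v/2}\sum_\phi\prod_eH_e(g_{\phi(e)}).$$
The sum runs over injective, type-preserving labelings that send the roots to $i_1,\dots,i_r$.

For fixed distinct root labels, non-isomorphic diagrams are orthogonal, and their second moments are bounded above and below. By Gaussian hypercontractivity, all their moments are bounded.

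Colour each index independently with a uniformly chosen vertex of $\alpha$. The *coloured version* of $M_\alpha$ keeps only the labelings that respect the colours. Its average over colourings is a fixed positive multiple of $M_\alpha$. In the coloured version, injectivity is automatic, and different edges of $\alpha$ use different Gaussian variables.

**Lemma 7.** *View $M_\alpha$ as a matrix whose row and column indices are the labels of two sets of roots. The sets may overlap and must cover all roots. If a path, possibly of length zero, joins the two sets, then the norm of this matrix is $\prec n^{(r-1)/2}$.*

*Proof.* It suffices to treat a coloured version $M$. Expand $\mathbb E\operatorname{tr}(MM^{\mathsf T})^p$. In a nonzero term, each labeled edge appears at least twice.

Let the path have $\ell$ edges. Its $2p$ images form a connected graph with at most $p\ell$ edges, so they use at most $p\ell+1$ labels. Every other vertex of $\alpha$ receives at most $p$ distinct labels. The expectation is therefore $O(n^{-pv}n^{p(v+r-1)+1})$. Take $p$ large. ∎

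A diagram with two roots is *proper* if it has an edge and every edge lies on a simple path between the roots. A proper diagram is a *link* if no non-root vertex separates the roots. Any other proper diagram is a link followed in series by a proper diagram. It has no edge between its roots, and its non-root vertices induce a connected graph. Lemma 7 gives $\|M_\alpha\|\prec\sqrt n$ for proper $\alpha$.

**Lemma 8.** *Let $F(g)$ be an equivariant $L$-Lipschitz matrix whose off-diagonal entries have mean $o(1)$. For every $\varepsilon>0$ there is a combination $F'$ of finitely many proper diagram matrices, with bounded coefficients, such that $\mathbb E|F-F'|^2\le\varepsilon n^2$ for large $n$. If the rows and columns have the same type, $F'$ also includes the term $(\mathbb EF_{11})I$.*

*Proof.* Each entry has variance at most $L^2$, so the diagonal fluctuations are negligible. The Jacobian has norm at most $L$ and rank $O(n^2)$. Hence $\mathbb E|\nabla F|^2=O(L^2n^2)$, and the Hermite components of degree above $k$ contribute $O(L^2n^2/k)$.

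By equivariance, the remaining off-diagonal part is a finite sum $\sum c_\alpha M_\alpha$ with bounded coefficients. The coefficient of the edgeless diagram is $o(1)$. We show that $c_\alpha\to0$ for every other diagram that is not proper.

Choose an edge $e$ that lies on no simple path between the roots. By Menger's theorem, a set of at most one vertex meets every path from the roots to the endpoints of $e$. For a coloured version $M$, integrate by parts in one Gaussian coordinate on $e$:
$$\mathbb E\langle F,M\rangle=\mathbb E\langle\nabla F,T\rangle.$$
The rows of $T$ are indexed by the labels of the roots, and its columns by the labels of the endpoints of $e$.

Orthogonality gives $\mathbb E|T|^2=O(n^2)$. Once the label of the separating vertex is fixed, $T$ factors into a row part and a column part. So $T$ has rank $O(n)$, and $\mathbb E\|T\|_*=O(n^{3/2})$.

It follows that $\mathbb E\langle F,M_\alpha\rangle=O(Ln^{3/2})$. The left side equals $c_\alpha\mathbb E|M_\alpha|^2$, so $c_\alpha=O(n^{-1/2})$. ∎

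### B.2 Products and Stein kernels

To multiply two diagram sums, we group terms according to which vertices receive a common label. We call these vertices *shared*. On an edge present in both diagrams, we expand the product in Hermite polynomials. The edge disappears when the constant term is chosen. All other edges survive.

In a given term, let $U$ be the set of non-root vertices left isolated. Let $q$ be the number of shared vertices outside $U$. Then
$$\text{every vertex of }U\text{, and each of its neighbours in either diagram, is shared.}\tag{B.1}$$
Summing over the labels of $U$ contributes a factor $O(n^{|U|})$. What remains is a diagram.

**Lemma 9.** *For proper $\alpha$, the matrix $M_\alpha/\sqrt n$ equals a noncommutative polynomial in the normalized link matrices $M_\beta/\sqrt n$, with bounded coefficients, plus an error of Frobenius norm $\prec1$.*

*Proof.* Let $\alpha$ be a link with roots $(i,k)$, and let $\beta$ be proper with roots $(k,j)$. Expand $n^{-1/2}\sum_kM_\alpha(i,k)M_\beta(k,j)$, treating $k$ as a shared non-root vertex.

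Suppose $i\ne j$. Counting vertices shows that each term is $O(n^{(1-q)/2})$ times a diagram. On a path from $k$ to $i$, the first vertex outside $U$ is shared, so $q\ge1$. If $q=1$ and $U$ is empty, the term is the series composition $\alpha\beta$.

Suppose $q=1$ and $U$ is nonempty. Follow a path in $\alpha$ from a vertex of $U$ to $i$, avoiding $k$ unless it starts there. By (B.1), it meets a shared vertex $w\notin U$ with $w\ne k$. Hence $k\in U$, and every path in $\alpha$ from $k$ to $i$ contains $w$. Since $\alpha$ is a link, $w=i$.

All other vertices of $\alpha$ are joined to $k$ by paths avoiding $i$, so they lie in $U$. Thus $\beta$ consists of the reversal of $\alpha$ followed by a smaller proper diagram $\beta'$. The term is a bounded multiple of $M_{\beta'}$.

If $i=j$, the coefficient is $O(n^{(2-q)/2})$. When $q=1$, all non-root vertices lie in $U$ and the term is deterministic. Altogether,
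$$\frac{M_\alpha M_\beta}n=\frac{M_{\alpha\beta}}{\sqrt n}+c\,\frac{M_{\beta'}}{\sqrt n}+c'I+E,\qquad |E|\prec1,$$
where $c$ and $c'$ are bounded and may vanish. Induct on the number of vertices, using Lemma 7 to propagate the errors. ∎

Each entry of $M_\alpha$ lies in a single Gaussian chaos, of degree $d_\alpha$ say. By Gaussian integration by parts [22], the array
$$T^{\alpha\beta}_{ijkl}=d_\alpha^{-1}\langle\nabla M_\alpha(i,j),\nabla M_\beta(k,l)\rangle$$
satisfies the Stein identity for the vector $\mathbf M$ of the entries of finitely many diagram matrices. That is, $\mathbb E[\mathbf M_aF(\mathbf M)]=\sum_b\mathbb E[T_{ab}\,\partial_bF(\mathbf M)]$.

For links, define Gaussian substitutes $M'_\alpha$, independent of $g$ and with the same off-diagonal variances as $M_\alpha$. Reversing a link transposes its substitute, and the substitutes are otherwise independent. A link isomorphic to its reversal receives a GOE matrix. Any other link receives a matrix with independent entries.

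**Lemma 10.** *(a) For links $\alpha,\beta$, the tensor $\mathcal E=T^{\alpha\beta}-\operatorname{Cov}(M'_\alpha,M'_\beta)$ satisfies $|\mathcal E|\prec n$. Each of its flattenings has norm $\prec\sqrt n$.*

*(b) At a fixed off-diagonal position $(i,j)$, the entries of finitely many proper diagrams that are not links are jointly asymptotically Gaussian. They are independent of $g_{ij}$.*

*Proof.* In each term of $T^{\alpha\beta}$, the two diagrams share the differentiated edge, and (B.1) still holds. Suppose the term has $r$ distinct roots. Counting vertices shows that it is $O(n^{(4-q-r)/2})$ times a diagram. Its Euclidean norm is therefore $\prec n^{2-q/2}$.

In $\alpha$, two disjoint paths lead from the endpoints of the differentiated edge to the roots. On each path, the first vertex outside $U$ is shared. So $q\ge2$.

*Part (a).* Terms with $q\ge3$ satisfy both bounds. Suppose $q=2$, and let $w,w'$ be the two shared vertices outside $U$. The parts of the two paths beyond $w$ and $w'$ survive, and the same is true in $\beta$. Thus every root is connected to $w$ or $w'$ in the surviving graph.

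If $w$ and $w'$ are connected in that graph, all the roots are connected. Lemma 7 then bounds every flattening by $\prec n^{(2-r)/2}n^{(r-1)/2}=\sqrt n$.

Otherwise, every path between the roots of $\alpha$ passes through both $w$ and $w'$. Since $\alpha$ is a link, these are its roots. An unshared vertex would lie on a path between them that avoids $U$. That path would survive, which is impossible. The same holds for $\beta$.

Such a term is therefore deterministic and has $\{i,j\}=\{k,l\}$. These terms sum to the covariance of the corresponding entries, which cancels against $\operatorname{Cov}(M'_\alpha,M'_\beta)$. The diagonals of the substitutes leave $O(n)$ bounded entries, of total norm $O(\sqrt n)$.

*Part (b).* Take $(k,l)=(i,j)$. A term has order one only if $q=2$, in which case all shared non-root vertices lie in $U$. The differentiated edge has a non-root endpoint, and the non-root vertices of each diagram are connected. By (B.1), they all lie in $U$, so the term is deterministic.

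The Stein kernel thus differs from its mean by $o(1)$ in $L^2$. This implies asymptotic normality [22]. None of these diagrams has an edge between its roots, so none involves $g_{ij}$. ∎

### B.3 Proof of Lemma 4

Fix $\varepsilon>0$. By equivariance and $\|\mathbb EG\|\le L$, the off-diagonal entries of $\sqrt n\,G$ have mean $O(n^{-1/2})$. Lemmas 8 and 9 give a polynomial $G_0$ in finitely many normalized link matrices with $\mathbb E|G-G_0|^2\le\varepsilon^2n$.

Pass to a subsequence along which the coefficients and the relative sizes of the types converge. By (3.3), at a cost $O(\varepsilon)$, we may study the Gaussian vector with covariance
$$K(\mathbf M)=G_0G_0^{\mathsf T}+\varepsilon^2I.$$

Interpolate by $\mathbf M_u=\sqrt u\,\mathbf M+\sqrt{1-u}\,\mathbf M'$. For smooth $F$ with polynomially bounded derivatives, the Stein identities give
$$\frac d{du}\mathbb EF(\mathbf M_u)=\frac12\,\mathbb E\sum_{a,b}\mathcal E_{ab}\,\partial_a\partial_bF(\mathbf M_u).\tag{B.2}$$
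Define
$$\Delta=\sum_{a,b}\mathcal E_{ab}\,\partial_a\partial_bK,\qquad \mathcal Q=\sum_{a,b}\mathcal E_{ab}\,\partial_aK\otimes\partial_bK.$$

Every word in the normalized matrices has operator norm $\prec1$. Up to the order of its indices, each term of $\mathcal Q$ is $\mathcal E/n$ with a word applied to each index. Each term of $\Delta$ contracts two indices of $\mathcal E/n$ against a word, whose Frobenius norm is $\prec\sqrt n$, and applies words to the other two. Lemma 10(a) therefore gives
$$|\Delta|\prec1,\qquad |\mathcal Q|\prec1,\qquad \max_{\text{flattenings}}\|\mathcal Q\|\prec n^{-1/2}.\tag{B.3}$$
The bound on $\Delta$ holds for any fixed polynomial $p$ in place of $K$. So (B.2) also gives
$$\mathbb E\operatorname{tr}p(\mathbf M/\sqrt n)-\mathbb E\operatorname{tr}p(\mathbf M'/\sqrt n)=o(n).\tag{B.4}$$

Now fix the channel $P$, or a Gaussian channel with $s\le\bar s$. For $x\sim\mathcal N(0,K)$, let $\mathsf I(K)$ be the mutual information and let $p_K$ be the law of the output $y$. Put $f(x)=\mathrm{KL}(p(\cdot\mid x)\Vert p_K)$. Holding $f$ fixed, we have
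$$\mathsf I(K+H)=\mathbb E_{\mathcal N(0,K+H)}f-\mathrm{KL}(p_{K+H}\Vert p_K).$$
Let $z=K^{-1}x$ and $S(y)=\mathbb E[zz^{\mathsf T}-K^{-1}\mid y]$. Differentiating twice gives
$$\sum_{a,b}\mathcal E_{ab}\,\partial_a\partial_b\,\mathsf I(K)=\tfrac12\langle\mathbb E\nabla^2f,\Delta\rangle+\tfrac14\langle\mathbb E\nabla^4f,\mathcal Q\rangle-\tfrac14\,\mathbb E\langle\mathcal Q,S\otimes S\rangle.\tag{B.5}$$
The expectations in (B.5) are over $x$ and $y$ only.

For the channel (3.2), every partial derivative of $f$ is bounded. For a Gaussian channel, $|\nabla f|\le s|x|$. The Poincaré inequality thus gives $\operatorname{Var}f\prec n$. Since $K\succeq\varepsilon^2I$, the Hermite expansion gives
$$|\mathbb E\nabla^kf|\le\sqrt{k!}\,\varepsilon^{-k}(\operatorname{Var}f)^{1/2}.$$
By (B.3), the first two terms of (B.5) are $\prec\sqrt n$.

In the last term, we may replace one copy of $S$ with $zz^{\mathsf T}-K^{-1}$. By (F4) and (B.3),
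$$|\mathbb E\langle\mathcal Q,S\otimes S\rangle|\le\big(\mathbb E\|\mathcal Q[zz^{\mathsf T}-K^{-1},\,\cdot\,]\|^2\big)^{1/2}\big(\mathbb E\|S\|_*^2\big)^{1/2}\prec n^{-1/2}\cdot n.$$
Integrating (B.2), we obtain $\mathbb E\,\mathsf I(K(\mathbf M))-\mathbb E\,\mathsf I(K(\mathbf M'))=o(n)$. This holds for $P$, and uniformly for $s\le\bar s$. The two Gaussian vectors therefore have the same defect up to $o(1)$.

The matrix $K(\mathbf M')$ is invariant in law under orthogonal conjugation. Its spectrum converges, with all moments, to a deterministic, compactly supported law. By (3.3), we may replace it with $O\Lambda O^{\mathsf T}$, where $O$ is Haar and $\Lambda$ is deterministic and bounded.

By (B.4), $(\operatorname{tr}\Lambda/n)^{1/2}$ differs from $(\mathbb E|G|^2/n)^{1/2}$ by $O(\varepsilon)+o(1)$. Rescale $\Lambda$ to have trace $n$, and apply Lemma 3 and (3.3). Letting $\varepsilon\to0$ completes the proof. ∎
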